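\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem*{defin*}{Definition}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathbb E}
\def\ep{\varepsilon}\def\de{\delta}\def\vt{\vartheta}\def\su{\subset}
\def\dimh{\dim_{\rm H}}\def\dimp{\dim_{\rm P}}
\def\la{\lessapprox}\def\ga{\gtrapprox}
\begin{document}

\title{Packing dimension of Furstenberg sets in $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a subset of $\R^n$ meets a line of every direction in a set of Hausdorff dimension at least $s$, then its packing dimension is at least $\frac{n-1}{2}+c\sqrt s$, where $c>0$ is absolute. We also construct such sets of packing dimension at most $\frac{n-1}{2}+Cn\sqrt s$, so the order $\sqrt s$ is sharp. As a consequence, the packing dimension version of the Furstenberg set conjecture holds in every dimension for all small $s$, and the conjectured bound is not the true one for packing dimension.
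\end{abstract}
\maketitle

\section{Introduction}

A set that contains a large piece of each member of a large family of affine subspaces should itself be large. H\'era, Keleti and M\'ath\'e \cite{HKM} proved a general estimate of this kind, which is sharp for full-dimensional pieces and families of dimension at most $1$. The central problem about smaller pieces concerns Furstenberg sets. For $0<s\le1$, a set $F\su\R^n$ is an \emph{$s$-Furstenberg set} if in every direction there is a line $\ell$ with $\dimh(F\cap\ell)\ge s$. The Furstenberg set conjecture, formulated in the plane by Wolff \cite{Wo} and in higher dimensions by Zhang \cite{Zh}, predicts that
\begin{equation}\label{conj}
\dimh F\ge \frac{n-1}{2}+\frac{n+1}{2}\,s .
\end{equation}

For $n=2$ this was proved by Ren and Wang \cite{RW}, building on Orponen and Shmerkin \cite{OS1}. The earlier planar bounds of Orponen \cite{Or} and Shmerkin \cite{Sh} were for packing dimension. The problem for hyperplanes was recently solved by Nie \cite{Ni}.

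For lines in $\R^n$, $n\ge3$, much less is known. Counting pairs of points gives the bound $\frac{n-1}2+s$. The Kakeya maximal estimate gives $ns$; this estimate now follows in all dimensions from OpenAI's local smoothing theorem, see \cite{Wa}. We know of no published proof of \eqref{conj} for any $n\ge3$ and $s<1$, even with packing dimension on the left.

In this paper we determine, for every $n$, the order of growth in $s$ of the minimal packing dimension.

\begin{theorem}\label{main}
There are absolute constants $c,C>0$ such that for all $n\ge2$ and $0<s\le 1$ the following hold.
\begin{enumerate}
\item Every $s$-Furstenberg set $F\su\R^n$ satisfies $\dimp F\ge\frac{n-1}2+c\sqrt s$.
\item Some $s$-Furstenberg set $F\su\R^n$ satisfies $\dimp F\le\frac{n-1}2+Cn\sqrt s$.
\end{enumerate}
\end{theorem}

For $s$ below a constant multiple of $n^{-2}$, the lower bound exceeds the right hand side of \eqref{conj}. In the plane it exceeds, for small $s$, the sharp Hausdorff dimension bound of Ren and Wang. We do not prove \eqref{conj} itself, since the argument needs $F$ to be small at all scales.

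The proof runs as follows. Suppose that $\dimp F<\frac{n-1}2+\ep$. At each scale we find an approximate group in $\R^{n-1}$ that is almost invariant under multiplication by a fixed projective image $\Theta$ of one intersection $F\cap\ell$. This step follows the reduction of Katz and Tao \cite{KT}. The group is then also almost invariant under products of $c/\ep$ differences of elements of $\Theta$. When differences are multiplied, their scales add. We show that about $s^{-1/2}$ summands produce every scale up to a bounded error, infinitely often. Finally, we show that an approximate group with multipliers of all sizes must be degenerate. This last step uses Hochman's inverse theorem \cite{Ho}. It is related in spirit to the projection theorems for uniformly perfect sets of directions in \cite{OS2,CSWZ}, which we do not use.

In Section \ref{s2} we state the general form of the lower bound and its corollaries. In Section \ref{s3} we prove it subject to three lemmas, which are proved in Sections \ref{s4}, \ref{s5} and \ref{s6}. The construction is in Section \ref{s7}.

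\begin{notation}
We write $d=n-1$. Logarithms are to base $2$. The number of dyadic cubes of side $r$ that meet $U$ is $|U|_r$. For a finitely supported random vector $X$ in $\R^d$ and an integer $u\ge0$, we put $X_u=\lfloor 2^uX\rfloor$ (coordinatewise) and $H_u(X)=H(X_u)$, where $H$ is Shannon entropy. Mutual information is denoted by $I$, and $X',X''$ are independent copies of $X$. A \emph{contraction} is an invertible linear map of norm at most $1$. The letter $C$ denotes absolute constants.
\end{notation}

\section{The most general theorem and its corollaries}\label{s2}

\begin{theorem}\label{gen}
There is an absolute constant $c>0$ with the following property. Let $n\ge2$, $0<s\le1$ and $F\su\R^n$. Suppose that the directions of the lines $\ell$ with $\dimh(F\cap\ell)\ge s$ form a set of positive outer measure. Then $\dimp F\ge\frac{n-1}2+c\sqrt s$.
\end{theorem}

No measurability is assumed. Part (1) of Theorem \ref{main} is a special case.

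\begin{cor}
If $0<s<(2c/(n+1))^2$, then every $s$-Furstenberg set $F\su\R^n$ satisfies
$$\dimp F>\frac{n-1}2+\frac{n+1}2\,s.$$
In this range the same bound holds for the upper box dimension of bounded $s$-Furstenberg sets, and \eqref{conj} holds strictly whenever $\dimh F=\dimp F$.
\end{cor}

\begin{proof}
Here $c\sqrt s>\frac{n+1}2s$, and upper box dimension is at least packing dimension.
\end{proof}

\section{The proof of Theorem \ref{gen}}\label{s3}

Fix a large integer $K$. For a random vector $X$ and $\theta\in\R$, put
$$D(\theta)=H_K(X+\theta X')-H_K(X).$$

\begin{defin*}
Let $\Theta\su\R$ be compact. A finitely supported random vector $X$ in $\R^d$ is an \emph{$(\eta,K)$-model} for $\Theta$ if
\begin{enumerate}
\item[(M1)] $H_u(X)\le \frac12du+\eta K$ for $0\le u\le K$;
\item[(M2)] $H_u(gX)\ge\frac12(du+\log|\det g|)-\eta K$ for $0\le u\le K$ and all contractions $g$;
\item[(M3)] $D(\theta)\le\eta K$ for all $\theta\in\Theta\cup(\Theta-\Theta)$.
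\end{enumerate}
\end{defin*}

Our models will satisfy $|X|\le R$ with $R$ independent of $K$. In this section and in Section \ref{s5}, the constants in $O(\cdot)$ depend only on $d$, $R$ and $\Theta$.

If two variables determine each other up to $O(1)$ possibilities, interchanging them changes entropies by $O(1)$. We use this without comment. For independent $X,V,W$ it gives
\begin{equation}\label{e1}
H_u(X+W)-H_u(X)=I(W;(X+W)_u)+O(1)\ge -O(1).
\end{equation}
By \eqref{e1} and data processing, for $u\le K$ and every contraction $g$,
\begin{equation}\label{e2}
H_u(gX+gW)-H_u(gX)\le H_K(X+W)-H_K(X)+O(1).
\end{equation}
We also use the Kaimanovich--Vershik inequality (see \cite{Ta}):
\begin{equation}\label{e3}
H_u(X+V+W)+H_u(V)\le H_u(X+V)+H_u(V+W)+O(1).
\end{equation}
Apply \eqref{e3} with $V=\vt X'$ and $W=\vt\theta X''$, and then use \eqref{e1} and \eqref{e2}. We obtain
\begin{equation}\label{sub}
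D(\vt\theta)\le D(\vt)+D(\theta)+O(1)\qquad(0<|\vt|\le1).
\end{equation}

\begin{lemma}\label{geo}
Let $F$ be as in Theorem \ref{gen}, let $\ep>0$, and suppose that $\dimp F<d/2+\ep$. Then there are $R>0$ and a compact set $\Theta\su\R$ of diameter at most $1$ with $\dimh\Theta>s/2$, such that for every large $K$ there is a $(C\ep,K)$-model $X$ for $\Theta$ with $|X|\le R$.
\end{lemma}

\begin{lemma}\label{ent}
Let $\eta=10^{-5}$, let $\Theta\su\R$ be compact and uncountable, and let $R,L\ge1$. Let $K$ be a sufficiently large multiple of $100$, and let $X$ be an $(\eta,K)$-model for $\Theta$ with $|X|\le R$. Then there is an integer $b\in[K/100,K]$ such that $D(\vt)>\eta K$ whenever $2^{-b-L}\le|\vt|\le2^{-b}$.
\end{lemma}

\begin{lemma}\label{sum}
Let $0<\sigma\le1/4$, and let $S$ be a set of nonnegative integers with $|S\cap[0,x)|\ge\sigma x$ for all large $x$. Then there are positive integers $k\le C\sigma^{-1/2}$ and $L_0$, and arbitrarily large $N\in S$, with the following property. Every integer is congruent modulo $N$ to $x_0+l$, where $0\le l\le L_0$ and $x_0$ is a sum of at most $k$ elements of $S\cap[0,N]$.
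\end{lemma}

\begin{proof}[Proof of Theorem \ref{gen}]
Suppose that $\dimp F<d/2+\ep$ with $\ep=c\sqrt s$, and take $\Theta$ from Lemma \ref{geo}. Let
$$S=\{\tau\in\Z_{\ge0}:\ 2^{-\tau-1}<|\theta-\theta'|\le2^{-\tau}\text{ for some }\theta,\theta'\in\Theta\}.$$
Consider a subset of $\Theta$ of diameter at most $2^{-\tau}$. It splits into two sets of diameter at most $2^{-\tau-1}$, and if $\tau\notin S$ it already has diameter at most $2^{-\tau-1}$. Hence $\Theta$ is covered by $2^{|S\cap[0,x)|}$ sets of diameter at most $2^{-x}$, for every integer $x\ge0$. So Lemma \ref{sum} applies with $\sigma=s/4$.

Take $k$, $L_0$ and a large $N$ from that lemma. Put $K=100kN$, and let $X$ be a $(C\ep,K)$-model. Let $b\in[K/100,K]$ be an integer, and write $b+L_0\equiv x_0+l\pmod N$ as in Lemma \ref{sum}. Since $x_0\le kN\le b$, the number $x=b+L_0-l$ equals $x_0$ plus at most $101k$ copies of $N$. Thus $x\in[b,b+L_0]$ is a sum of at most $102k$ elements of $S$.

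Let $\vt$ be the product of corresponding differences of elements of $\Theta$. Then $2^{-b-L}\le|\vt|\le2^{-b}$ with $L=L_0+102k$. By (M3) and \eqref{sub},
$$D(\vt)\le102k\,(C\ep K+O(1)).$$
We have $k\ep\le Cc$. If $c$ is small and $N$ is large, then $X$ is a $(10^{-5},K)$-model and $D(\vt)\le10^{-5}K$. As $b$ was arbitrary, this contradicts Lemma \ref{ent}.
\end{proof}

\section{Geometric arguments}\label{s4}

In this section we prove Lemma \ref{geo}. Put $\de=2^{-K}$. We write $x\la y$ if $x\le\de^{-C\ep}y$ for all large $K$, and $x\approx y$ if $x\la y\la x$. Constants in $O(\cdot)$ may depend on $F$ and on the choices made below, but not on $K$.

We use two standard tools. Both are stated for $\Z^d$ in the references, and pass to $\de$-covering numbers by rounding.

The first is the Pl\"unnecke--Ruzsa calculus \cite[Chapters 2 and 6]{TV}. For bounded sets with $|U|_\de\approx|V|_\de\approx\de^{-d/2}$, write $U\sim V$ if $|U+V|_\de\la\de^{-d/2}$. Then $U\sim V\sim W$ implies $U\sim W$ and $|U+V-W|_\de\la\de^{-d/2}$.

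The second is the Balog--Szemer\'edi--Gowers theorem, in the form of \cite[Lemma 2.1]{Bo} (see also \cite[Section 6.4]{TV}). Let $U,V\su\de\Z^d$ be bounded sets of size $\la\de^{-d/2}$, and let $\kappa>0$ be bounded away from $0$ and $\infty$. Suppose that $\Gamma\su U\times V$ satisfies $|\Gamma|\ga\de^{-d}$ and $|\{x+\kappa y:(x,y)\in\Gamma\}|_\de\la\de^{-d/2}$. Then there are $A\su U$ and $B\su V$ with $A\sim\kappa B$ and $|\Gamma\cap(A\times B)|\ga\de^{-d}$.

\subsection*{Reductions}
The set $F$ is covered by countably many compact sets of upper box dimension less than $d/2+\ep$. By countable stability and a choice of coordinates, we may therefore assume the following. The set $F$ is compact and has upper box dimension less than $d/2+\ep$. For each $v$ in a bounded set $\Omega\su\R^d$ of positive outer measure there is a line $\ell_v=\{(t,a_v+tv):t\in\R\}$ such that $T_v=\{t:(t,a_v+tv)\in F\}$ has dimension greater than $s/2$.

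Let $t_0=\min T_v$ and $t_1=\max T_v$. After shrinking $\Omega$, there is $r>0$ independent of $v$ such that $T_v^*=T_v\cap[t_0+r,t_1-r]$ has dimension greater than $s/2$. Choose $t_2\in T_v^*$ and put
$$\kappa_v(t)=\frac{t-t_0}{t_1-t},\qquad \Theta_v=\{\kappa_v(t)/\kappa_v(t_2):t\in T_v^*\}.$$
The set $\Theta_v$ is compact, has dimension greater than $s/2$, and does not depend on $K$.

Call $v$ \emph{$K$-bad} if $\Theta_v$ has no $(C\ep,K)$-model bounded by $R$, where $C$ and $R$ are the constants produced below. We show that for large $K$ the $K$-bad slopes have outer measure at most $\de^\ep$. By the Borel--Cantelli lemma, some $v\in\Omega$ is then $K$-bad for only finitely many $K$. A suitable compact piece of $\Theta_v$ proves the lemma.

So suppose that the $K$-bad slopes have outer measure greater than $\de^{\ep}$.

\subsection*{Localization to a tube}
Let $\mathcal Q$ be the family of dyadic $\de$-cubes that meet $F$, so $|\mathcal Q|\le\de^{-d/2-\ep}$. Call $Q\in\mathcal Q$ \emph{heavy} if $|F\cap Q|_{2^{-u}\de}\ge\de^{-5\ep}2^{du/2}$ for some $0\le u\le K$. Since $|F|_{2^{-u}\de}\le\de^{-d/2-2\ep}2^{du/2}$, at most $(K+1)\de^{-d/2+3\ep}$ cubes are heavy.

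Two cubes near $\ell_v$ whose $t$-coordinates differ by at least $r/2$ determine $v$ up to $O(\de)$. Also, every $t$ is at distance at least $r$ from $t_0$ or from $t_1$. These two facts have two consequences.

First, the slopes $v$ for which $\ell_v\cap F$ meets a heavy cube have outer measure $O(K\de^{2\ep})$.

Second, fix a large constant $R_1$, and consider the slopes $v$ for which more than $\de^{-4\ep}$ cubes of $\mathcal Q$ lie within $R_1\de$ of $\ell_v$. Each such slope accounts for more than $\de^{-4\ep}$ of the $|\mathcal Q|^2$ pairs of cubes. So these slopes have outer measure $O(\de^{2\ep})$.

Discard both sets of slopes. By pigeonholing, there is a set of remaining bad slopes, of outer measure at least $\de^{d+3\ep}/2$, for which the points of $\ell_v$ above $t_0$ and $t_1$ lie in fixed cubes $Q_0$ and $Q_1$. These lines are within $O(\de)$ of each other near $F$. If $R_1$ is large, then together they meet $F$ in at most $\de^{-4\ep}$ cubes, none of them heavy. So we can also fix the cube $Q_2$ that contains the point above $t_2$. Take a $\de^2$-separated set $\mathcal V$ of these slopes with $|\mathcal V|\ga\de^{-d}$.

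Fix $v_0\in\mathcal V$ and put $y_v(t)=\de^{-1}(a_v-a_{v_0}+t(v-v_0))$. These affine functions have bounded coefficients and $\de$-separated slopes. For each of the cubes $Q$ above, let $t_Q$ be the $t$-coordinate of its centre, and put
$$B_Q=\{\de^{-1}(x-a_{v_0}-tv_0):(t,x)\in F\cap Q\}.$$
As $Q$ is not heavy,
\begin{equation}\label{BQ}
|B_Q|_{2^{-u}}\la2^{du/2}\qquad(0\le u\le K).
\end{equation}
If $\ell_v$ meets $F\cap Q$, then $y_v(t_Q)$ is within $O(\de)$ of $B_Q$.

\subsection*{The approximate group}
Let $y_v^0$ and $y_v^1$ be $y_v(t_{Q_0})$ and $y_v(t_{Q_1})$, rounded to $\de\Z^d$. The map $v\mapsto y^1_v-y^0_v$ is $O(1)$-to-one on $\mathcal V$.

Say that $v$ \emph{uses} $Q$ if $(t,a_v+tv)\in Q$ for some $t\in T_v^*$. In that case $\kappa_Q=(t_Q-t_{Q_0})/(t_{Q_1}-t_Q)$ equals $\kappa_v(t)+O(\de)$, and
\begin{equation}\label{rel}
y_v^0+\kappa_Qy_v^1=(1+\kappa_Q)\,y_v(t_Q)+O(\de).
\end{equation}
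Put $\kappa=\kappa_{Q_2}$. By \eqref{BQ}, \eqref{rel} and the Balog--Szemer\'edi--Gowers theorem, there are $A,B\su\de\Z^d$ and $\mathcal V'\su\mathcal V$ such that
$$A\sim\kappa B,\qquad|\mathcal V'|\ga\de^{-d},\qquad(y^0_v,y^1_v)\in A\times B\quad(v\in\mathcal V').$$
Here $B$ lies within $O(\de)$ of $B_{Q_1}$. Let $X$ be uniformly distributed on $B$. It is bounded independently of $K$, and (M1) follows from \eqref{BQ}.

Call $Q$ \emph{popular} if it is used by at least $\de^{5\ep}|\mathcal V'|$ slopes of $\mathcal V'$. There are at most $\de^{-4\ep}$ cubes, so some $v\in\mathcal V'$ uses only popular cubes. For popular $Q$, the Balog--Szemer\'edi--Gowers theorem gives $A'\su A$ and $B'\su B$ with $A'\sim\kappa_QB'$. Since $A\sim A$ and $B\sim B$, we get
$$\kappa B\sim A\sim A'\sim\kappa_QB'\sim\kappa_QB.$$
Hence $B\sim\theta B$ for all $\theta\in\Theta_v$. It follows that $|B+\theta B-\theta'B|_\de\la|B|$ for all $\theta,\theta'\in\Theta_v$. This gives (M3) for $\Theta_v$.

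Finally, let $\Lambda=g^{-1}([0,2^{-u})^d)$, where $g$ is a contraction and $u\le K$. This set contains a ball of radius $\de/2$. Let $n_A$ and $n_B$ be the least numbers of translates of $\Lambda$ that cover $A$ and $B$. Let $M$ be the largest number of points of $B$ in one translate. From $|B-A|_\de\ga\de^{-d}$ we get $n_An_B\ga1/\mathrm{vol}(\Lambda)$. On the other hand,
$$Mn_A\la|A+\kappa B|_\de\la|B|,\qquad Mn_B\la|B+B|_\de\la|B|.$$
Multiplying these gives $M/|B|\la\mathrm{vol}(\Lambda)^{1/2}$, which implies (M2). Thus $v$ is not $K$-bad, a contradiction. \qed

\section{The proof of Lemma \ref{ent}, entropy argument}\label{s5}

For a probability measure $\mu$, let $H_m(\mu)$ be its entropy for the dyadic partition of side $2^{-m}$. Its level $i$ \emph{components} are its normalized restrictions to dyadic cubes of side $2^{-i}$, rescaled to the unit cube. A random component is chosen according to the masses of the cubes.

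Let $V\su\R^d$ be a subspace. The measure $\mu$ is \emph{$(V,\ep_1)$-concentrated} if it gives mass at least $1-\ep_1$ to the $\ep_1$-neighbourhood of a translate of $V$. It is \emph{$(V,\ep_1,m)$-saturated} if $H_m(\mu)\ge H_m(\pi_{V^\perp}\mu)+(\dim V-\ep_1)m$.

\begin{theorem*}[Hochman {\cite[Theorem 2.8]{Ho}}]
For every $\ep_1>0$ and $m$ there is $\de_1>0$ such that the following holds for all large $p$. Let $\mu,\nu$ be probability measures on $[-1,1]^d$ with $H_p(\mu*\nu)<H_p(\mu)+\de_1p$. Choose $i\in\{0,\dots,p\}$ uniformly. Then there are subspaces $V_0,\dots,V_p$ such that, with probability greater than $1-\ep_1$, a random level $i$ component of $\mu$ is $(V_i,\ep_1,m)$-saturated and a random level $i$ component of $\nu$ is $(V_i,\ep_1)$-concentrated.
\end{theorem*}

Suppose that Lemma \ref{ent} fails. Then for every integer $b\in[K/100,K]$ there is $\vt_b$ with
\begin{equation}\label{hyp}
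2^{-b-L}\le|\vt_b|\le2^{-b},\qquad D(\vt_b)\le\eta K .
\end{equation}

We choose parameters in this order: $\ep_1$ small in terms of $d$; $m$ large; $\gamma$ small; $p$ large; a finite subset of $\Theta$; and finally $K$ large. For a unit vector $z$, let $\pi_z$ be the orthogonal projection onto $z^\perp$.

\subsection*{Step 1: coordinates in which no direction is full}
For a contraction $g$ put
$$\Psi(g)=\frac1K\sum_{u=1}^K\Big(H_u(gX)-\frac{du}2\Big)-\frac23\log|\det g|.$$
By (M1), $\Psi(\mathrm{id})\le\eta K$. By (M2), $\Psi(g)\ge-\frac16\log|\det g|-\eta K$. Choose $g$ with $\Psi(g)\le\inf\Psi+1$ and put $Y=gX$. Then $-\log|\det g|\le13\eta K$, so
\begin{equation}\label{lowY}
H_u(Y)\ge\tfrac12du-8\eta K\qquad(0\le u\le K).
\end{equation}

Let $g_z$ multiply $z$ by $2^{-m}$ and fix $z^\perp$. Put
$$f_z(u)=H(Y_{u+m}\mid Y_u)-H((\pi_zY)_{u+m}\mid Y_u).$$
The variable $(g_zY)_{u+m}$ and the pair $(Y_u,(\pi_zY)_{u+m})$ determine each other up to $O(1)$ possibilities. So $f_z(u)=H_{u+m}(Y)-H_{u+m}(g_zY)+O(1)$, and $f_z(u)\ge-O(1)$. Since $\Psi(g_zg)\ge\Psi(g)-1$, for every $z$ we have
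\begin{equation}\label{bal}
\frac1K\sum_{u=0}^{K-m}f_z(u)\le\frac23m+O(1).
\end{equation}
We will find a direction $z$ that violates \eqref{bal}.

\subsection*{Step 2: a convolution with almost no entropy growth}
For $\theta\in\Theta$ put $Z^\theta=Y+\theta Y'$ and
$$J^\theta(u,w)=I(Z^\theta_{u+p};Y'_{w+p}\mid Z^\theta_u,Y'_w)\ge0 .$$
This is the mixed second difference, with step $p$, of $I(Z^\theta_u;Y'_w)$. Telescoping in each pair of residue classes modulo $p$ gives $\sum_{0\le u,w\le K-p}J^\theta(u,w)\le3dp^2K$.

Let $W=\{0,\dots,K/100-1\}$. Call an integer $\tau\in[0,K/2]$ \emph{bad for $\theta$} if the average of $J^\theta(w+\tau,w)$ over $w\in W$ exceeds $\gamma$. Each $\theta$ has at most $300dp^2/\gamma$ bad integers.

Fix an integer $M>300dp^2/\gamma$. As $\Theta$ contains a perfect set, we can label the leaves of a binary tree of depth $M$ by points of $\Theta$, and its inner nodes by nonnegative integers, so that the following hold. The integers increase strictly along each branch. Two leaves that split at a node with label $\tau$ have distance in $[2^{-\tau-2},2^{-\tau}]$. This tree does not depend on $K$.

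Suppose that every node had a child for all of whose leaves the label of the node is bad. Following these children would give a leaf with $M$ bad integers, which is impossible. So there are $\theta,\theta'\in\Theta$ and $\tau$, bad for neither of them, with $2^{-\tau-2}\le|\theta-\theta'|\le2^{-\tau}$.

Put $\mathcal C^\theta_w=(Z^\theta_{w+\tau},Y'_w)$. Interchanging $\theta$ and $\theta'$ if necessary, we may assume that
$$\sum_{w\in W}H(Z^{\theta'}_{w+\tau+p}\mid\mathcal C_w^{\theta'})\le\sum_{w\in W}H(Z^{\theta}_{w+\tau+p}\mid\mathcal C_w^{\theta}).$$
Write $Z=Z^\theta$, so that $Z^{\theta'}=Z+(\theta'-\theta)Y'$. The variables $\mathcal C_w^\theta$ and $\mathcal C_w^{\theta'}$ determine each other up to $O(1)$ possibilities. So we may replace $\mathcal C_w^{\theta'}$ by $\mathcal C_w^\theta$ on the left, with an error $O(1)$ in each term.

Choose $w\in W$ uniformly, and then choose a random value of $\mathcal C_w^\theta$. Let $\mu$ and $\nu$ be the conditional laws of $Z$ and $(\theta'-\theta)Y'$. Rescale both by $2^{w+\tau}$, and translate them into $[-1,1]^d$, using an integer translation for $\mu$.

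By Pinsker's inequality, the conditional joint law of $(Z_{w+\tau+p},Y'_{w+p})$ has expected total variation distance $O(\sqrt\gamma)$ from the product of its marginals. This pair takes $2^{O(p)}$ values, and it determines $Z^{\theta'}_{w+\tau+p}$ up to $O(1)$ possibilities. Hence
\begin{equation}\label{nogrowth}
\E\,[H_p(\mu*\nu)-H_p(\mu)]\le O(\sqrt\gamma\,p+1).
\end{equation}

The measure $\nu$ has large entropy. Indeed, $I(Y';Z_K)\le\eta K+O(1)$ by \eqref{e1}, \eqref{e2} and (M3). Telescoping and \eqref{lowY} give
$$\sum_{w\in W}H(Y'_{w+p}\mid Y'_w,Z_K)\ge p\,H(Y'_{K/100}\mid Z_K)-O(p^2)\ge p\Big(\frac{dK}{200}-10\eta K\Big).$$
Therefore
\begin{equation}\label{nubig}
\E\,H_p(\nu)\ge dp/3 .
\end{equation}

\subsection*{Step 3: full directions}
The quantity inside the expectation in \eqref{nogrowth} is at least $-O(1)$. So Hochman's theorem applies to $\mu,\nu$ with probability at least $0.99$.

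When it applies, let $\varphi$ be the proportion of indices $i$ with $V_i\ne\{0\}$. Otherwise put $\varphi=0$. With $l=\lfloor\log(1/\ep_1)\rfloor$, a $(\{0\},\ep_1)$-concentrated component has $H_l\le\ep_1dl+C_d$, where $C_d$ depends only on $d$. Every component has $H_l\le dl$. Moreover, $H_p(\nu)/p$ is the average of $H_l/l$ over the components of $\nu$, up to an error $O(l/p)$. Thus $H_p(\nu)/p\le d\varphi+d/100$ whenever the theorem applies, provided that $\ep_1$ is small and $p$ is large. By \eqref{nubig}, $\E\varphi\ge0.3$.

Choose $w\in W$ and $i\in\{0,\dots,p\}$ uniformly, and put $j=w+\tau+i$. Let $G$ be a random value of $(Z_j,Y'_w)$, and let $Z^G$ have the conditional law of $Z$. After rescaling, this law is a random level $i$ component of $\mu$. So with probability at least $1/4$ it is $(V_i,\ep_1,m)$-saturated with $V_i\neq\{0\}$. In that case every unit vector $z\in V_i$ satisfies
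\begin{equation}\label{sat}
H_{j+m}(Z^G)-H_{j+m}(\pi_zZ^G)\ge(1-\ep_1)m-O(1)\ge0.9m .
\end{equation}

\subsection*{Step 4: spreading one direction to most scales}
Let $Y''$ be independent of everything above. For $j+K/100\le u\le K-m$ put
$$e(G,u)=H((Y''+\vt_{u-j}Z^G)_{u+m}\mid Y''_u)-H(Y''_{u+m}\mid Y''_u).$$
By \eqref{e1}, $e(G,u)\ge-O(1)$.

Fix $b$, and let $\Delta(u)=H_u(Y''+\vt_bZ)-H_u(Y'')$. By \eqref{e1}--\eqref{sub}, \eqref{hyp} and (M3), for $u\le K$,
$$-O(1)\le\Delta(u)\le D(\vt_b)+D(\vt_b\theta)+O(1)\le3\eta K+O(1).$$
Consequently
$$\sum_{u=0}^{K-m}\big(\Delta(u+m)-\Delta(u)\big)\le3\eta mK+O(m).$$
Conditioning on $Z$ and $Y''_u$ shows that every term of this sum is at least $-O(1)$. For fixed $w,i$ and $u=j+b$, we can condition instead on $G$ and $Y''_u$, which determine $(Y''+\vt_bZ)_u$ up to $O(1)$ possibilities. This shows that the term is at least $\E_G\,e(G,u)-O(1)$.

Now sum over $b$, and average over $w$ and $i$. We obtain
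$$\E\sum_u e(G,u)\le100K\,(3\eta m+O(1)).$$
By Markov's inequality and Step 3, we can fix $w,i,G$ and $z$ such that \eqref{sat} holds and
\begin{equation}\label{esmall}
\sum_ue(G,u)\le400K\,(3\eta m+O(1)).
\end{equation}

Put $V=\vt_{u-j}Z^G$. By \eqref{hyp} and \eqref{sat},
$$H(V_{u+m}\mid(\pi_zV)_{u+m})\ge0.9m-dL-O(1).$$
Split the entropy of $Y''+V$ into the entropy of its projection and the conditional entropy given the projection. Condition the first part on $V$ and the second part on $Y''$. This gives
$$H((Y''+V)_{u+m}\mid Y''_u)\ge H((\pi_zY'')_{u+m}\mid Y''_u)+0.9m-dL-O(1).$$
In other words,
$$f_z(u)\ge0.9m-dL-e(G,u)-O(1).$$
This holds for at least $0.97K$ values of $u$. By \eqref{esmall}, the left hand side of \eqref{bal} is at least
$$0.87m-1200\eta m-dL-O(1).$$
For large $m$ this exceeds $0.8m$, contradicting \eqref{bal}. \qed

\section{The proof of Lemma \ref{sum}, sumset argument}\label{s6}

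Put $\rho=\sigma^{-1/2}\ge2$. For $N\in S$, let $\Sigma$ be the image of $(S\cap[0,N])\cup\{0,1,\dots,L_1\}$ in $\Z/N\Z$. The integer $L_1\ge1$ is chosen below and does not depend on $N$. Write $j\Sigma$ for the $j$-fold sumset, and let $h$ be the least integer with $h\Sigma=\Z/N\Z$. It suffices to show that $h\le C\rho$ for arbitrarily large $N\in S$, since then we can take $k=\lfloor C\rho\rfloor$ and $L_0=kL_1$.

\subsection*{Case 1: $S\cap[x,\rho x]=\emptyset$ for arbitrarily large $x$}
Take $L_1=1$, and let $N=\max(S\cap[0,x])$ for a large such $x$. Then $|S\cap[0,N]|\ge\sigma\rho x\ge N/\rho$, so $|\Sigma|\ge N/(2\rho)$.

Since $0,1\in\Sigma$, the set $\Sigma$ meets at least two cosets of every proper subgroup. Kneser's theorem \cite[Theorem 5.5]{TV} therefore gives $|(j+1)\Sigma|\ge\min\{N,|j\Sigma|+|\Sigma|/2\}$. Hence $h\le4\rho+1$.

\subsection*{Case 2: $S\cap[x,\rho x]\ne\emptyset$ for all $x\ge x_1$}
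Take $L_1=\lceil\rho x_1\rceil$, and let $N\in S$ be large. Then $|\Sigma|\ge N/\rho^2$. We first claim that
\begin{equation}\label{four}
|j\Sigma|\ge\alpha N\quad\Longrightarrow\quad h\le(4+\log(1/\alpha))\,(j+12\rho/\alpha).
\end{equation}

Let $\mu$ be the uniform measure on $j\Sigma$. By Parseval's identity, $\sum_\xi|\hat\mu(\xi)|^2\le1/\alpha$. So at most $4/\alpha$ frequencies $\xi$ with $1\le|\xi|\le N/2$ satisfy $|\hat\mu(\xi)|>1/2$.

For each of them there is $\tau\in\Sigma$ with $\frac1{2\rho}\le\frac{|\xi|\tau}N\le\frac12$. If $N/(2\rho|\xi|)\ge x_1$, take $\tau\in S$. Otherwise take $\tau=\lfloor N/(2|\xi|)\rfloor\le L_1$. The uniform measure on the progression $\{i\tau:0\le i<\lceil2\rho\rceil\}$ then has Fourier coefficient of modulus at most $1/2$ at $\xi$.

Let $\lambda$ be the convolution of $\mu$ with all these measures. It is supported on sums of at most $j+12\rho/\alpha$ elements of $\Sigma$, and $|\hat\lambda(\xi)|\le\min\{1/2,|\hat\mu(\xi)|\}$ for $\xi\ne0$. For $t=3+\lceil\log(1/\alpha)\rceil$ we get $\sum_{\xi\ne0}|\hat\lambda(\xi)|^t\le1/2$. So $\lambda^{*t}$ has full support, which proves \eqref{four}.

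Next we find a dense sumset with far fewer than $h$ summands. Since $N/|\Sigma|\le\rho^2$, there is a power of two $j\le\rho$ such that $A=j\Sigma$ satisfies $|2A|\le4|A|$. By the Pl\"unnecke--Ruzsa inequality, $|3A-A|\le256|A|$.

By Ruzsa's covering lemma, there is $U\su2A-A$ with $|U|\le256$ and $2A-A\su U+A-A$. By induction, $mA-A\su(m-1)U+A-A$ for all $m\ge1$. Taking $m=\lceil h/j\rceil$, we get
$$\Z/N\Z=(m-1)U+A-A.$$

Let $q$ be a positive integer and put $m'=\lceil m/q\rceil$. The set $(m-1)U$ is covered by $q^{256}$ translates of
$$U'=\Big\{\sum_{x\in U}n_xx:\ 0\le n_x<m'\Big\}.$$
Write each $x\in U$ as $a_x+b_x-c_x$ with $a_x,b_x,c_x\in A$. Then $U'+m'\sum_xc_x$ is contained in the sumset $P=(512m')A$. Hence $|P+A-A|\ge q^{-256}N$.

Ruzsa's triangle inequality gives $|P+A-A|\le|P+2A|\,|2A|/|A|\le4|P+2A|$. Moreover, $P+2A=j'\Sigma$ with $j'\le512h/q+1026\rho$. So \eqref{four} yields
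$$h\le(6+256\log q)\,\big(512h/q+1026\rho+48q^{256}\rho\big).$$
If $q$ is a sufficiently large absolute constant, the term containing $h$ on the right is at most $h/2$. Hence $h\le C\rho$. \qed

\section{The construction}\label{s7}

In this section we prove part (2) of Theorem \ref{main}. We may assume that $s\le1/32$. Let $q\ge4$ be the largest power of two with $1/(2q^2)\ge s$, so that $1/q\le C\sqrt s$. Put $P_j=(q^52^q)^j$, and write $\{x\}$ for the fractional part of $x$. All positions below are nonnegative integers.

\subsection*{The digits of the fibres}
Let $S$ be the set of those $\tau$ for which $\{\tau/P_j\}<1/q$ for every $j\ge1$ with $\tau\le q2^qP_{j+1}$.

Given a large $K$, let $j$ be maximal with $P_j/q\le K$. For $q2^qP_{j-1}<\tau<K$, only the conditions with indices $j-1$ and $j$ matter. At least $K/q^2$ integers $\tau<K$ satisfy both, and $q2^qP_{j-1}\le K/q^3$. So $S$ has lower density at least $1/(2q^2)$. Therefore
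$$T=\Big\{\sum_{\tau\in S}\omega_\tau2^{-\tau}:\omega_\tau\in\{0,1\}\Big\}\su[0,2]$$
has Hausdorff dimension at least $s$.

\subsection*{The digits of the lines}
For $qP_j\le K<qP_{j+1}$ with $j\ge2$, put $\lambda=\min\{1,\frac1q\lfloor\log\frac K{qP_j}\rfloor\}$ and
$$U_K=\Big\{u:\Big\{\frac u{P_j}\Big\}<\frac\lambda2\Big\}\cup\Big\{u:\Big\{\frac u{P_j}\Big\}\ge\lambda,\ \Big\{\frac u{P_{j-1}}\Big\}<\frac12\Big\}.$$
This set has period $P_j$ and density $1/2$. The pattern with $\lambda=1$ and index $j-1$ is the pattern with $\lambda=0$ and index $j$. When $K$ doubles, $\lambda$ increases by at most $1/q$, which changes the pattern on a set of density at most $2/q$.

Let $U=\{u\ge qP_2:u\in U_u\}$. Summing over dyadic ranges of $u$, we see that for large $K$,
\begin{equation}\label{mis}
|(U\triangle U_K)\cap[0,K]|\le CK/q .
\end{equation}
So $A=\{\sum_{u\in U}\omega_u2^{-u}:\omega_u\in\{0,1\}\}$ has Hausdorff dimension at least $1/2-C/q$.

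\subsection*{The size of the slices}
Keep $K$, $j$ and $\lambda$ as in the definition of $U_K$. Every $\tau\in S\cap[0,K]$ satisfies $\{\tau/P_j\}<1/q$. In particular, $|S\cap[0,K]|\le CK/q$. If $\lambda<1$, these $\tau$ also satisfy $\{\tau/P_{j-1}\}<1/q$.

It follows that $U_K+(S\cap[0,K])$ is contained in the set obtained from $U_K$ by replacing the thresholds $\lambda/2$ and $1/2$ with $\lambda/2+1/q$ and $1/2+1/q$. Let $V$ be the part of that set in $[0,K]$. Then $|V|\le K/2+CK/q$, and $V$ is a union of $O_q(1)$ intervals.

Let $t\in T$ and $a,v\in A$, all truncated after position $K$. Fix $t$, and fix the digits of $a$ and $v$ outside $U_K$. By \eqref{mis} there are at most $2^{CK/q}$ choices. The remaining part of $a+tv$ equals
$$\sum_{u\in V}n_u2^{-u}+O(K2^{-K}),$$
with integers $0\le n_u\le K+2$. An interval $[u_1,u_2]$ of $V$ contributes at most $(2K+5)2^{u_2-u_1}$ different values to this sum. Hence
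$$F_1=\{(t,a+tv):t\in T,\ a,v\in A^d\}$$
has upper box dimension at most $d/2+Cd/q$.

\subsection*{All directions}
By Marstrand's projection theorem \cite{Ma}, there is $t^*\in[3,4]$ with $\dimh(A+t^*A)\ge1-C/q$. Keleti and M\'ath\'e \cite{KM} proved that every nonempty Borel set $E\su\R$ satisfies
$$\dimh E=1-\inf\{\dimp B:\ B\text{ Borel},\ E+B=\R\}.$$
So there is a set $B$ with $\dimp B\le C/q$ and $A+t^*A+B=\R$. The set $F_0=F_1+(\{0\}\times B^d)$ has packing dimension at most $d/2+Cd/q$.

Every $w\in\R^d$ can be written as $a+b+t^*v$ with $a,v\in A^d$ and $b\in B^d$. The line $x=a+b+tv$ meets $F_0$ above every $t\in T$. The projective map $(t,x)\mapsto(1,x)/(t-t^*)$ preserves dimensions on $[0,2]\times\R^d$, and it sends this line to a line of direction $(1,w)$. The union of $n$ copies of the image of $F_0$, obtained by permuting coordinates, is an $s$-Furstenberg set. Its packing dimension is at most $\frac{n-1}2+Cn\sqrt s$. \qed

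\begin{thebibliography}{CSWZ}
\bibitem[Bo]{Bo} J. Bourgain, On the dimension of Kakeya sets and related maximal inequalities, \emph{Geom. Funct. Anal.} 9 (1999).
\bibitem[CSWZ]{CSWZ} A. Cohen, P. Shmerkin, H. Wang, D. Zakharov, Spread-out Furstenberg sets II: general configurations and fractal restricted projections, arXiv:2610.13682.
\bibitem[HKM]{HKM} K. H\'era, T. Keleti, A. M\'ath\'e, Hausdorff dimension of unions of affine subspaces and of Furstenberg-type sets, arXiv:1701.02299.
\bibitem[Ho]{Ho} M. Hochman, On self-similar sets with overlaps and inverse theorems for entropy in $\R^d$, arXiv:1503.09043.
\bibitem[KT]{KT} N. Katz, T. Tao, Some connections between Falconer's distance set conjecture and sets of Furstenburg type, \emph{New York J. Math.} 7 (2001).
\bibitem[KM]{KM} T. Keleti, A. M\'ath\'e, Equivalences between different forms of the Kakeya conjecture and duality of Hausdorff and packing dimensions for additive complements, arXiv:2203.15731.
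\bibitem[Ma]{Ma} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.
\bibitem[Ni]{Ni} P. Nie, Hyperplane Furstenberg sets in higher dimensions, arXiv:2611.03504.
\bibitem[Or]{Or} T. Orponen, An improved bound on the packing dimension of Furstenberg sets in the plane, \emph{J. Eur. Math. Soc.} 22 (2020).
\bibitem[OS1]{OS1} T. Orponen, P. Shmerkin, Projections, Furstenberg sets, and the $ABC$ sum-product problem, arXiv:2301.10199.
\bibitem[OS2]{OS2} T. Orponen, P. Shmerkin, Spread-out Furstenberg sets I: the sticky case, arXiv:2610.13677.
\bibitem[RW]{RW} K. Ren, H. Wang, Furstenberg sets estimate in the plane, arXiv:2308.08819.
\bibitem[Sh]{Sh} P. Shmerkin, On the packing dimension of Furstenberg sets, \emph{J. Anal. Math.} 146 (2022).
\bibitem[Ta]{Ta} T. Tao, Sumset and inverse sumset theory for Shannon entropy, \emph{Combin. Probab. Comput.} 19 (2010).
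\bibitem[TV]{TV} T. Tao, V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.
\bibitem[Wa]{Wa} X. Wang, OpenAI's proof of the local smoothing conjecture: a harmonic analytic perspective, arXiv:2611.30274.
\bibitem[Wo]{Wo} T. Wolff, Recent work connected with the Kakeya problem, in \emph{Prospects in Mathematics}, Amer. Math. Soc., 1999.
\bibitem[Zh]{Zh} R. Zhang, Polynomials with dense zero sets and discrete models of the Kakeya conjecture and the Furstenberg set problem, \emph{Selecta Math.} 23 (2017).
\end{thebibliography}

\end{document}
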